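\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\FF{\mathbb{F}}
\newcommand{\bbar}{\overline}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Prob}{\operatorname{Prob}}

\title{On Hilbert's tenth problem for Galois automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ be an automorphism of $\bbar{\Q}.$ We show that for Haar-almost all $\sigma,$ no algorithm decides whether a system of polynomial equations in unknowns $x_i$ and their images $\sigma(x_i)$ is solvable in algebraic numbers. In fact, one explicit system defines $\Z.$ In characteristic zero, this takes the undecidability theorem of Cherlin and Jarden from two automorphisms to one, and from arbitrary sentences to equations. We also determine which real numbers occur as the probability that a system is solvable: they are exactly the limits of computable nondecreasing sequences of rational numbers in $[0,1].$

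The same system defines $\Z$ in every difference field of characteristic zero in which $\sigma(z)-z=1$ has no solution and the eigenvalues of $\sigma$ form an infinite group of roots of unity. For the full first-order theory no exceptional set is needed: $(\bbar{\Q},\sigma)$ is decidable if and only if $\sigma^2=1.$
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a field with an automorphism $\sigma.$ By a \emph{system} we mean a finite set of polynomial equations with integer coefficients in unknowns $x_i$ and their iterates $\sigma^j(x_i),$ $j\geq 0.$ A subset of $K$ is \emph{Diophantine} if it is the set of values taken by one of the unknowns on the solutions of a system. \emph{Hilbert's tenth problem} for $(K,\sigma)$ asks for an algorithm which decides whether a given system has a solution in $K.$ Our main example is $K=\bbar{\Q},$ with $\sigma$ chosen at random for the Haar measure on $G_{\Q}=\Gal(\bbar{\Q}/\Q).$

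Two neighbouring problems are decidable. The first is solvability in \emph{some} difference field of characteristic zero. This is settled by the decidability of the theory of existentially closed difference fields \cite{Mac97, CH99}. The second concerns the fixed field of $\sigma.$ By the theorem of Jarden and Kiehne \cite{JK75}, which builds on the work of Ax \cite{Ax68}, a first-order sentence in the language of rings holds in this field with a rational probability, and the probability can be computed.

In the other direction, Cherlin and Jarden \cite{CJ86} considered an infinite finitely generated field $k$ and $e$ random elements of its absolute Galois group. For $e\geq 2$ they proved that the set of sentences which hold almost surely in $(\bbar{k},\sigma_1,\dots,\sigma_e)$ is undecidable; see also \cite[Chapter 29]{FJ08}. Their argument does not apply to $e=1,$ and they left that case open. Their theorem concerns the full first-order theory, and we know of no published analogue for equations, for any $e.$ Undecidability results for difference equations in rings of sequences, rather than in fields, can be found in \cite{PSW20}.

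The existential form of the problem, with a single automorphism, is the following.

\begin{ques}\label{ques:H10} Is Hilbert's tenth problem for $(\bbar{\Q},\sigma)$ decidable for a random $\sigma\in G_{\Q}$?\end{ques}

The answer is negative, and $\Q$ may be replaced by many other fields.

\begin{theo}\label{th:random} Let $k$ be a finitely generated extension of $\Q$ or a finite extension of $\Q_p.$ For almost all $\sigma\in G_k,$ the set $\Z$ is Diophantine in $(\bbar{k},\sigma),$ and Hilbert's tenth problem for $(\bbar{k},\sigma)$ is undecidable.

Moreover, no algorithm accepts every system which is solvable for almost all $\sigma\in G_k$ and rejects every system which is solvable for no $\sigma\in G_k.$\end{theo}

The case of $e$ automorphisms follows, by writing equations which involve only $\sigma_1.$

We deduce Theorem \ref{th:random} from a statement about abstract difference fields. Denote by $F\subset K$ the fixed field of $\sigma.$ An \emph{eigenvalue} of $\sigma$ is an element $\zeta\in F$ such that $\sigma(x)=\zeta x$ for some $x\in K^*.$ The eigenvalues form a subgroup $\Lambda\subset F^*.$ We will use two conditions:
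\begin{enumerate}
\item[(A)] the equation $\sigma(z)-z=1$ has no solution in $K;$
\item[(B)] every element of $\Lambda$ is a root of unity.
\end{enumerate}
In characteristic zero both hold if all orbits of $\sigma$ are finite (Lemma \ref{lem:finite_orbits}). Consider the following system in $n$ and thirteen further unknowns, where $i=1,2:$
\begin{equation}\label{eq:system}
\begin{gathered}
\sigma(\zeta)=\zeta,\qquad \sigma(x)=\zeta x,\qquad u(1-x)=1,\\
\sigma(\eta_i)=\eta_i,\qquad \sigma(y_i)=\eta_iy_i,\qquad \sigma(\beta_i)=\beta_i,\\
\sigma(s_i)-s_i=y_iu-1,\qquad \sigma(z_i)-z_i=y_iu^2-\beta_i,\\
n=\beta_1-\beta_2.
\end{gathered}
\end{equation}

\begin{theo}\label{th:main} Let $(K,\sigma)$ be a difference field of characteristic zero satisfying {\rm (A)} and {\rm (B)}, and let $n\in K.$ Then \eqref{eq:system} is solvable in $K$ if and only if $n$ is an integer and $|n|$ is smaller than the order of some element of $\Lambda.$ In particular, if $\Lambda$ is infinite, then \eqref{eq:system} defines $\Z.$\end{theo}

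The theorem also applies to particular automorphisms. One of them comes from the algebraically closed field of series $\sum_{i\in\Q}[a_i]p^i$ with well-ordered support and Teichm\"uller coefficients, $a_i\in\bbar{\FF}_p$ \cite{P93}. Raising each $a_i$ to the $p$-th power is an automorphism of this field. We write $\varphi_p$ for its restriction to $\bbar{\Q}$ or to $\bbar{\Q}_p,$ which is well defined up to conjugacy.

\begin{cor}\label{cor:examples} The set $\Z$ is Diophantine in each of the following difference fields.

1) $(\bbar{k},\sigma),$ where $k$ has characteristic zero and contains all roots of unity, and $\sigma\in G_k$ is any element other than $1.$ This includes the field of complex Puiseux series with its monodromy.

2) $(\bbar{\Q},\varphi_p)$ and $(\bbar{\Q}_p,\varphi_p),$ for every prime $p.$

3) $(\C_p,\sigma),$ where $\sigma\neq 1$ lies in the inertia group of $\Q_p$ and topologically generates a group of order prime to $p.$\end{cor}

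For a system $\Sigma,$ let $\Prob(\Sigma)$ be the Haar measure of the set of those $\sigma\in G_{\Q}$ for which $\Sigma$ is solvable in $(\bbar{\Q},\sigma).$ This set is open. In contrast with the rational probabilities of \cite{JK75}, the numbers $\Prob(\Sigma)$ are as complicated as their definition allows.

\begin{theo}\label{th:probabilities} 1) A real number has the form $\Prob(\Sigma)$ if and only if it is the limit of a computable nondecreasing sequence of rational numbers in $[0,1].$

2) The set of systems with $\Prob(\Sigma)>0$ is $\Sigma_1^0$-complete, and the set of systems with $\Prob(\Sigma)=1$ is $\Pi_2^0$-complete.\end{theo}

Thus some of these probabilities are not computable, and the systems which are almost surely solvable cannot even be listed. If universal quantifiers are allowed, we can treat every automorphism.

\begin{theo}\label{th:every} Let $(K,\sigma)$ be a difference field of characteristic zero in which all orbits of $\sigma$ are finite. If $\sigma$ has infinite order, then $\N$ is defined in $(K,\sigma)$ by an $\exists\forall$-formula without parameters. If $K$ is algebraically closed, then the theory of $(K,\sigma)$ is decidable if and only if $\sigma^2=1.$\end{theo}

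\begin{remark} We do not know whether the null set in Theorem \ref{th:random} can be reduced to the elements of finite order. We also make no claim in positive characteristic, where condition {\rm (A)} typically fails.\end{remark}

The starting point of the proofs is that averaging over an orbit of $\sigma$ is a Diophantine operation. On a Kummer orbit the average selects an arithmetic progression of terms from a geometric series, and a logarithmic derivative turns the first exponent of this progression into an element of $K.$ Recovering an integer from an $n$-th power by differentiation is a familiar device in Hilbert's tenth problem, going back to Denef \cite{De78}. In the proof of Theorem \ref{th:every} we adapt the way in which Kartas \cite{Ka22} codes finite sets by means of a linear functional.

{\noindent{\bf Notation.}} {\it All fields have characteristic zero, and $\N$ contains $0.$ We write $\bbar{k}$ for an algebraic closure of $k,$ and $G_k=\Gal(\bbar{k}/k).$ The words ``almost all'' refer to the normalized Haar measure. For a difference field $(K,\sigma),$ the letters $F$ and $\Lambda$ always denote the fixed field and the group of eigenvalues.}

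\section{Averages over orbits}
\label{sec:averages}

Here we show that the average of an element over its orbit is determined by a single difference equation.

\begin{defi} Suppose that $a\in K$ has finite orbit, and choose $M>0$ with $\sigma^M(a)=a.$ The average of $a$ is
$$\tau(a)=\frac1M\sum_{j=0}^{M-1}\sigma^j(a)\in F.$$\end{defi}

This does not depend on $M.$ The elements with finite orbit form a subfield of $K$ containing $F,$ and $\tau$ is $F$-linear on it.

\begin{lemma}\label{lem:finite_orbits} If all orbits of $\sigma$ are finite, then {\rm (A)} and {\rm (B)} hold. This applies to $(\bbar{k},\sigma)$ for every $\sigma\in G_k.$\end{lemma}

\begin{proof} If $\sigma(z)=z+1,$ then $\sigma^j(z)=z+j,$ so the orbit of $z$ is infinite. If $\zeta\in F$ and $\sigma(x)=\zeta x$ with $x\neq 0,$ then $\sigma^j(x)=\zeta^jx.$ The orbit of $x$ is therefore finite only if $\zeta$ is a root of unity.\end{proof}

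The next statement is a form of the additive Hilbert Theorem 90.

\begin{lemma}\label{lem:H90} Assume {\rm (A)}. Let $a\in K$ have finite orbit, and let $c\in F.$ Then the equation $\sigma(z)-z=a-c$ is solvable in $K$ if and only if $c=\tau(a).$\end{lemma}

\begin{proof} Choose $M>0$ with $\sigma^M(a)=a,$ and put $z_0=\frac1M\sum_{j=0}^{M-1}j\sigma^j(a).$ Then
$$\sigma(z_0)-z_0=\frac1M\Big((M-1)a-\sum_{j=1}^{M-1}\sigma^j(a)\Big)=a-\tau(a),$$
which proves the ``if'' part.

Suppose that $\sigma(z)-z=a-c$ and that $d=\tau(a)-c$ is nonzero. Since $d\in F,$ the element $z'=(z-z_0)/d$ satisfies $\sigma(z')-z'=1.$ This contradicts (A).\end{proof}

\section{Averages over Kummer orbits}
\label{sec:computations}

The following computation is where the integers appear.

\begin{prop}\label{prop:computation} Let $\zeta,\eta\in F$ be roots of unity, and let $m$ be the order of $\zeta.$ Let $x,y\in K$ satisfy
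$$\sigma(x)=\zeta x,\qquad \sigma(y)=\eta y,\qquad x\neq 1,$$
and put $u=(1-x)^{-1}.$ Then $x^m\neq 1,$ the elements $yu$ and $yu^2$ have finite orbits, and the following holds.

1) If $\eta$ is not a power of $\zeta,$ then $\tau(yu)=0.$

2) If $\eta=\zeta^{-b}$ with $0\leq b<m,$ then
$$\tau(yu)=\frac{yx^b}{1-x^m},\qquad \tau(yu^2)=\tau(yu)\cdot\Big(b+1+\frac{mx^m}{1-x^m}\Big).$$\end{prop}

\begin{proof} We have
$$1-x^m=\prod_{j=0}^{m-1}(1-\zeta^jx)=\prod_{j=0}^{m-1}\sigma^j(1-x)\neq 0.$$
Choose $M>0$ with $\zeta^M=\eta^M=1.$ Then $\sigma^M$ fixes $x$ and $y.$ For $r=1,2$ we get $\tau(yu^r)=y\,R_r(x),$ where
$$R_r(X)=\frac1M\sum_{j=0}^{M-1}\frac{\eta^j}{(1-\zeta^jX)^r}\in F(X).$$

We identify these rational functions by expanding them at $X=0.$ The average of $(\eta\zeta^{\nu})^j$ over $0\leq j<M$ is $1$ if $\eta\zeta^{\nu}=1,$ and is $0$ otherwise. Hence
$$R_1(X)=\sum_{\nu\geq 0,\ \eta\zeta^{\nu}=1}X^{\nu},\qquad R_2(X)=\sum_{\nu\geq 0,\ \eta\zeta^{\nu}=1}(\nu+1)X^{\nu}.$$
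In case 1) both sums are empty. In case 2) the exponent $\nu$ runs through $b+m\N,$ so that
$$R_1(X)=\frac{X^b}{1-X^m},\qquad R_2(X)=R_1(X)+XR_1'(X)=R_1(X)\Big(b+1+\frac{mX^m}{1-X^m}\Big).$$
No denominator vanishes at $X=x,$ and the proposition follows by substitution.\end{proof}

As a first application, the order of an eigenvalue can be read off from two averages. Consider the following system in $N$ and further unknowns, where $r=1,2:$
\begin{equation}\label{eq:order}
\begin{gathered}
\sigma(\zeta)=\zeta,\qquad \sigma(x)=\zeta x,\qquad xx'=1,\qquad u(1-x)=1,\\
\sigma(c_r)=c_r,\qquad \sigma(z_r)-z_r=u^r-c_r,\qquad c_2-c_1=Nc_1(c_1-1).
\end{gathered}
\end{equation}

\begin{cor}\label{cor:order} Assume {\rm (A)} and {\rm (B)}, and let $N\in K.$ Then \eqref{eq:order} is solvable if and only if $N$ is the order of an element of $\Lambda.$\end{cor}

\begin{proof} The first line of \eqref{eq:order} says that $\zeta\in\Lambda,$ that $x\neq 0,1$ is an eigenvector for $\zeta,$ and that $u=(1-x)^{-1}.$ Every $\zeta\in\Lambda$ has such an eigenvector, because we may replace $x$ by $2x.$

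Let $m$ be the order of $\zeta.$ By Lemma \ref{lem:H90}, the equations for $c_r$ and $z_r$ are solvable exactly when $c_r=\tau(u^r).$ Proposition \ref{prop:computation} with $y=\eta=1$ then gives
$$c_1=\frac{1}{1-x^m},\qquad c_1-1=\frac{x^m}{1-x^m},\qquad c_2-c_1=m\,c_1(c_1-1).$$
Since $c_1(c_1-1)\neq 0,$ the last equation of \eqref{eq:order} is equivalent to $N=m.$\end{proof}

\section{Eigenvalues of a random automorphism}
\label{sec:eigenvalues}

To apply Theorem \ref{th:main} we need a supply of eigenvalues. They come from Lagrange resolvents.

\begin{lemma}\label{lem:resolvent} Let $\zeta\in F$ be a root of unity of order $m.$ If $\sigma$ has a finite orbit whose length is divisible by $m,$ then $\zeta\in\Lambda.$\end{lemma}

\begin{proof} Let $M$ be the length of this orbit, and let $L$ be the field which it generates over $F.$ Then $\sigma$ restricts to an automorphism of $L$ of order $M.$ By the linear independence of distinct automorphisms, there is $a\in L$ such that
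$$x=\sum_{j=0}^{M-1}\zeta^{-j}\sigma^j(a)\neq 0.$$
As $\zeta^M=1,$ we have $\sigma(x)=\zeta x.$\end{proof}

The abundance of fixed roots of unity in the next statement is due to Jarden \cite{Ja75} for finitely generated fields. We include the short argument.

\begin{prop}\label{prop:random} Let $k$ be a finitely generated extension of $\Q$ or a finite extension of $\Q_p.$ For almost all $\sigma\in G_k,$ the group $\Lambda$ of $(\bbar{k},\sigma)$ consists of all roots of unity fixed by $\sigma,$ and it is infinite.\end{prop}

\begin{proof} By Lemmas \ref{lem:finite_orbits} and \ref{lem:resolvent}, it is enough to check that almost all $\sigma$ have the following two properties.
\begin{enumerate}
\item[(i)] Every positive integer divides the length of some orbit of $\sigma.$
\item[(ii)] The automorphism $\sigma$ fixes infinitely many roots of unity.
\end{enumerate}

First let $k$ be $\Q$ or a finite extension of $\Q_p.$ Then $k$ has a Galois extension with group $\hat{\Z}.$ For $\Q$ we take the compositum of the cyclotomic $\Z_{\ell}$-extensions, and in the local case the maximal unramified extension. The image $s\in\hat{\Z}=\prod_{\ell}\Z_{\ell}$ of $\sigma$ is Haar distributed, so almost surely all components of $s$ are nonzero. In that case, for any $m>0$ there is $N$ such that the order of $s$ in $\Z/N$ is divisible by $m.$ This order is the length of the orbit of a primitive element of the subextension of degree $N.$ This gives (i).

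For $k=\Q,$ let $A_{\ell}$ be the event that $\sigma$ fixes the $\ell$-th roots of unity. As $\ell$ runs over the odd primes, these events are independent, because the cyclotomic character $G_{\Q}\to\hat{\Z}^*$ is surjective. The probability of $A_{\ell}$ is $1/(\ell-1).$ The sum of these probabilities diverges, and (ii) follows from the Borel--Cantelli lemma.

For a local field $k$ with residue field $\FF_q,$ we apply the same lemma to the independent events $s\in\ell\hat{\Z},$ of probability $1/\ell.$ Whenever such an event occurs, $\sigma$ fixes the roots of unity of order $q^{\ell}-1.$

Finally, let $k$ be finitely generated over $\Q.$ The restriction map $G_k\to G_{\Q}$ has open image, and it sends the Haar measure of $G_k$ to the Haar measure of this image. So the preimage of a null set is null. Properties (i) and (ii) pass from $\sigma|_{\bbar{\Q}}$ to $\sigma,$ which completes the proof.\end{proof}

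\section{Proof of Theorem \ref{th:main} and its consequences}
\label{sec:proof}

We first analyse the system \eqref{eq:system}, and then specialize to Galois automorphisms. The only result on Diophantine equations that we need is the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{DPR61, Mat70}, in the following form. From an algorithm which lists a set $S\subset\Z,$ one can compute a polynomial $f\in\Z[T,T_1,\dots,T_d]$ such that $S$ is the set of those $t\in\Z$ for which $f(t,T_1,\dots,T_d)$ has an integer zero. In particular, the set of polynomials with an integer zero is $\Sigma_1^0$-complete.

\subsection{The system \eqref{eq:system}}

Suppose that we are given a solution of \eqref{eq:system}.

If $x=0,$ then $u=1,$ and
$$\sigma(z_i-s_i)-(z_i-s_i)=1-\beta_i\in F.$$
By (A) we have $\beta_1=\beta_2=1,$ so $n=0.$ This is smaller than the order of $1\in\Lambda.$

Now let $x\neq 0.$ We also have $y_i\neq 0,$ since otherwise $\sigma(s_i)-s_i=-1,$ contrary to (A). Thus $\zeta,\eta_1,\eta_2$ belong to $\Lambda,$ and they are roots of unity by (B). Let $m$ be the order of $\zeta.$ The elements $y_iu$ and $y_iu^2$ have finite orbits, and Lemma \ref{lem:H90} gives
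$$\tau(y_iu)=1,\qquad \tau(y_iu^2)=\beta_i.$$
The first equality excludes case 1) of Proposition \ref{prop:computation}. Hence $\eta_i=\zeta^{-b_i}$ with $0\leq b_i<m,$ and case 2) yields
\begin{equation}\label{eq:beta}
\beta_i=b_i+1+\frac{mx^m}{1-x^m}.
\end{equation}
Therefore $n=b_1-b_2$ is an integer, and $|n|<m.$

Conversely, let $\zeta\in\Lambda$ have order $m,$ and let $n$ be an integer with $|n|<m.$ Write $n=b_1-b_2$ with $0\leq b_i<m.$ Choose an eigenvector $x\neq 0,1$ for $\zeta.$ Then $x^m\in F,$ and $x^m\neq 1$ by Proposition \ref{prop:computation}. Put
$$u=(1-x)^{-1},\qquad \eta_i=\zeta^{-b_i},\qquad y_i=(1-x^m)x^{-b_i},$$
and define $\beta_i\in F$ by \eqref{eq:beta}. We have $\sigma(y_i)=\eta_iy_i,$ and Proposition \ref{prop:computation} gives $\tau(y_iu)=1$ and $\tau(y_iu^2)=\beta_i.$ Lemma \ref{lem:H90} now supplies $s_i$ and $z_i,$ so \eqref{eq:system} is solvable.

A field has only finitely many roots of unity of each order. So if $\Lambda$ is infinite, then the orders of its elements are unbounded, and every integer occurs. Theorem \ref{th:main} is proved.

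\subsection{Random automorphisms}
\label{ssec:random}

We prove Theorem \ref{th:random}. By Lemma \ref{lem:finite_orbits}, Proposition \ref{prop:random} and Theorem \ref{th:main}, the system \eqref{eq:system} defines a subset of $\Z$ for every $\sigma\in G_k,$ and it defines $\Z$ for almost all $\sigma.$

Given $f\in\Z[T_1,\dots,T_d],$ let $\Sigma_f$ consist of the equation $f(n_1,\dots,n_d)=0$ together with a copy of \eqref{eq:system} for each $n_j.$ If $f$ has no integer zero, then $\Sigma_f$ is solvable for no $\sigma.$ If $f$ has an integer zero, then $\Sigma_f$ is solvable for every $\sigma$ with infinite $\Lambda.$ An algorithm of either kind mentioned in Theorem \ref{th:random} would therefore decide whether $f$ has an integer zero, which is impossible.

\subsection{Particular automorphisms}

We prove Corollary \ref{cor:examples}.

1) The fixed field of $\sigma$ contains $\sqrt{-1},$ so $\sigma$ has infinite order by the Artin--Schreier theorem. Hence the lengths of its orbits are unbounded. If $M$ is such a length, then a primitive $M$-th root of unity lies in $\Lambda$ by Lemma \ref{lem:resolvent}. So $\Lambda$ is infinite, and Theorem \ref{th:main} applies.

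2) By a theorem of Efimov \cite[Theorem 1.2]{Ef24}, we have $\varphi_p(\zeta)=\zeta^{-1}$ for every root of unity $\zeta$ of $p$-power order. Thus $\sigma=\varphi_p^2$ fixes all these roots of unity.

On roots of unity of order prime to $p,$ the automorphism $\varphi_p$ is the $p$-th power map. A primitive root of unity of order $p^{2m}-1$ therefore has a $\sigma$-orbit of length $m,$ for every $m>0.$ By Lemma \ref{lem:resolvent}, all roots of unity of $p$-power order are eigenvalues of $\sigma.$ Hence $\Z$ is defined by \eqref{eq:system} with $\varphi_p^2$ in place of $\sigma,$ and this is a system for $\varphi_p.$

3) Here the orbits need not be finite, so we check (A) and (B) directly. Choose positive integers $n_j$ which tend to $1$ in $\Z_p$ and to $0$ in $\Z_{\ell}$ for every $\ell\neq p.$ Then $\sigma^{n_j}\to 1$ in $G_{\Q_p},$ so $\sigma^{n_j}(a)\to a$ for every $a\in\C_p.$

If $\sigma(z)-z=1,$ then $n_j=\sigma^{n_j}(z)-z$ tends both to $1$ and to $0.$ This proves (A).

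If $\zeta\in\Lambda,$ then $|\zeta|=1$ and $\zeta^{n_j}\to 1.$ Write $\zeta=\omega\zeta_1,$ where $\omega$ is a root of unity of order prime to $p$ and $|\zeta_1-1|<1.$ Then $\zeta^{n_j}\to\zeta_1,$ so $\zeta=\omega.$ This proves (B).

The element $\sigma$ does not lie in the wild inertia group, which is a pro-$p$ group. The tame quotient of the inertia group is torsion-free, so the image of $\sigma$ in it has infinite order. Consequently the roots of unity $\sigma(p^{1/m})/p^{1/m},$ with $p\nmid m,$ take infinitely many values. They are fixed by the inertia group, and so they belong to $\Lambda.$ Theorem \ref{th:main} applies once more.

\section{Proof of Theorem \ref{th:probabilities}}
\label{sec:probabilities}

We approximate $\Prob(\Sigma)$ from below, and then realize a family of infinite products as probabilities.

\begin{lemma}\label{lem:from_below} From a system $\Sigma$ one can compute a nondecreasing sequence of rational numbers $r_N\in[0,1]$ with limit $\Prob(\Sigma).$\end{lemma}

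\begin{proof} Fix a computable presentation $a_1,a_2,\dots$ of $\bbar{\Q}.$ Let $L_N$ be the Galois closure of $\Q(a_1,\dots,a_N);$ its Galois group over $\Q$ can be computed. Let $U_N\subset G_{\Q}$ be the set of those $\sigma$ for which $\Sigma$ has a solution with all coordinates among $a_1,\dots,a_N.$

Whether $\sigma\in U_N$ depends only on $\sigma|_{L_N},$ and this can be decided by a finite search. So the measure $r_N$ of $U_N$ is a computable rational number. The sets $U_N$ increase, and their union is the set of all $\sigma$ for which $\Sigma$ is solvable.\end{proof}

For a set $S$ of odd primes, put
$$\rho(S)=1-\prod_{\ell\in S}\Big(1-\frac{1}{\ell-1}\Big).$$
Then $\rho(S)<1$ if $S$ is finite, and $\rho(S)=1$ if $S$ contains all sufficiently large primes.

\begin{lemma}\label{lem:products} From an algorithm which lists a set $S$ of odd primes, one can compute a system $\Sigma_S$ with $\Prob(\Sigma_S)=\rho(S).$\end{lemma}

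\begin{proof} Choose a Diophantine definition $f(T,T_1,\dots,T_d)$ of $S$ over $\Z.$ Let $\Sigma_S$ consist of the equation $f(N,n_1,\dots,n_d)=0,$ a copy of \eqref{eq:system} for each $n_j,$ and the system \eqref{eq:order} for $N.$

Let $\sigma\in G_{\Q}$ satisfy the conclusion of Proposition \ref{prop:random}. By Theorem \ref{th:main} and Corollary \ref{cor:order}, the system $\Sigma_S$ is solvable if and only if $\sigma$ has an eigenvalue whose order lies in $S.$ This means that $\sigma$ fixes the $\ell$-th roots of unity for some $\ell\in S.$ Hence $\Prob(\Sigma_S)$ is the probability of the union of the independent events $A_{\ell},$ $\ell\in S,$ from the proof of Proposition \ref{prop:random}. That probability is $\rho(S).$\end{proof}

Now we prove part 1) of the theorem. One implication is Lemma \ref{lem:from_below}. For the other, let $r_1\leq r_2\leq\dots$ be a computable sequence of rational numbers in $[0,1]$ with limit $r.$ We compute finite sets of odd primes $\emptyset=S_0\subset S_1\subset\dots$ such that
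$$r_N-\frac1N\leq\rho(S_N)\leq r_N\qquad\text{for } N\geq 1.$$

Start from $S_{N-1},$ which satisfies $\rho(S_{N-1})\leq r_N.$ As long as the value of $\rho$ is smaller than $r_N-1/N,$ adjoin the least prime $\ell>N+1$ which is not yet in the set. The process stops, since otherwise the values of $\rho$ would tend to $1.$ Each step increases $\rho$ by at most $1/(\ell-1)<1/N,$ so the value never exceeds $r_N.$ The resulting set is $S_N.$

The union $S$ of the sets $S_N$ can be listed, and $\rho(S)=r.$ By Lemma \ref{lem:products} we have $r=\Prob(\Sigma_S).$

It remains to prove part 2). In the notation of Lemma \ref{lem:from_below}, we have $\Prob(\Sigma)>0$ if and only if $r_N>0$ for some $N.$ Likewise, $\Prob(\Sigma)=1$ if and only if for every $j>0$ there is $N$ with $r_N>1-1/j.$ So the two sets belong to $\Sigma_1^0$ and $\Pi_2^0$ respectively.

The map $f\mapsto\Sigma_f$ of Subsection \ref{ssec:random} shows that the first set is $\Sigma_1^0$-hard. For the second, suppose that we are given an algorithm which lists a set $W\subset\N.$ Let $S$ consist of the first $|W|$ odd primes, or of all odd primes if $W$ is infinite. An algorithm listing $S$ can be computed from the given one, and $\Prob(\Sigma_S)=1$ exactly when $W$ is infinite. The infinitude of $W$ is a $\Pi_2^0$-complete property, so the second set is $\Pi_2^0$-hard. This proves Theorem \ref{th:probabilities}.

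\section{Proof of Theorem \ref{th:every}}
\label{sec:every}

Assume that all orbits of $\sigma$ are finite, so that $\tau$ is defined on all of $K.$ By Lemmas \ref{lem:finite_orbits} and \ref{lem:H90}, the graph of $\tau$ is Diophantine. For $v\in K\setminus F$ and $g\in K,$ put
$$Z(v,g)=\Big\{t\in F:\ \tau\Big(\frac{g}{t-v}\Big)=0\Big\}.$$
Since $\tau$ is a function with Diophantine graph, both the condition $t\in Z(v,g)$ and its negation are existential. Each of them is therefore also universal.

\begin{lemma}\label{lem:finite_sets} Every set $Z(v,g)$ is either finite or equal to $F.$ If $\sigma$ has infinite order, then every finite subset of $F$ is of the form $Z(v,g).$\end{lemma}

\begin{proof} Choose $M>0$ such that $\sigma^M$ fixes $v$ and $g.$ For $t\in F$ we have
$$\tau\Big(\frac{g}{t-v}\Big)=\frac1M\sum_{j=0}^{M-1}\frac{\sigma^j(g)}{t-\sigma^j(v)}.$$
The right-hand side is a rational function of $t$ without poles in $F,$ which gives the first assertion.

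Let $S\subset F$ be finite. If $\sigma$ has infinite order, then the lengths of its orbits are unbounded. Choose $v$ with an orbit of length $M>\max(1,|S|),$ and put
$$P(T)=\prod_{j=0}^{M-1}(T-\sigma^j(v)),\qquad R(T)=\prod_{s\in S}(T-s),\qquad g=\frac{MR(v)}{P'(v)}.$$
The polynomials $P$ and $R$ have coefficients in $F,$ the roots of $P$ are simple, and $\deg R<\deg P.$ The partial fraction decomposition of $R/P$ gives
$$\tau\Big(\frac{g}{t-v}\Big)=\sum_{j=0}^{M-1}\frac{R(\sigma^j(v))}{P'(\sigma^j(v))\,(t-\sigma^j(v))}=\frac{R(t)}{P(t)}.$$
Hence $Z(v,g)=S.$\end{proof}

Suppose that $\sigma$ has infinite order. We claim that an element $n\in K$ lies in $\N$ if and only if there are $v\in K\setminus F,$ $g\in K$ and $t_0\in F$ such that the set $Z=Z(v,g)$ satisfies
$$t_0\notin Z,\qquad n\in Z,\qquad \forall t\ \big(t\in Z\Rightarrow (t=0\ \text{or}\ t-1\in Z)\big).$$
Indeed, if $n\in\N,$ then Lemma \ref{lem:finite_sets} allows us to take $Z=\{0,\dots,n\}$ and $t_0=-1.$ Conversely, the first condition makes $Z$ finite. If $n\notin\N,$ the other two conditions put the infinitely many elements $n,n-1,n-2,\dots$ into $Z,$ a contradiction.

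By the observation preceding Lemma \ref{lem:finite_sets}, this description is an $\exists\forall$-formula. It defines $(\N,+,\cdot)$ inside $K,$ so the theory of $(K,\sigma)$ is undecidable.

Finally, suppose that $K$ is algebraically closed and that $\sigma$ has finite order. By the Artin--Schreier theorem, either $\sigma=1,$ or $F$ is real closed and $\sigma$ is the conjugation of $K=F(\sqrt{-1}).$ In both cases $\sigma^2=1,$ and the theory is decidable by Tarski's theorems on algebraically closed and real closed fields. This proves Theorem \ref{th:every}.

\end{document}
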